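\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}
\title[]{\textbf{THE BEILINSON-BLOCH HEIGHT AS A MINIMAL N\'ERON-TATE HEIGHT}}
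\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over $\Qb$ and let $B$ be one with complex multiplication. We prove an exact formula for the Beilinson-Bloch height of codimension two cycles on the eigenspaces of $h^1(A)\otimes h^1(B)\otimes h^1(B)$ which do not come from products of divisors. Up to an explicit factor, the height is the infimum of a degree times a N\'eron-Tate height, taken over the effective one-cycles which represent the class. We also show that on every abelian variety over $\Qb$ the Beauville components of degree $s<0$ or $s>2$ lie in the radical of the height pairing.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Maillot and R\"ossler \cite{MR} obtained a canonical Green current for the zero section of an abelian scheme from the metrized Poincar\'e bundle. Kings and Scarponi \cite{KS} showed that its arithmetic cycle class is already determined by its eigenvalue under $[n]^*$. This is the analogue in top codimension of Tate's description of the canonical height.

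The canonical height has a second description, as the limit of $h(nx)/n^2$ for a naive height $h$. It therefore measures how much height is needed to write down a divisor class. In higher codimension its place is taken by the pairing of Beilinson \cite{Bei} and Bloch \cite{Bl1}, which K\"unnemann \cite{Ku} constructed for all abelian varieties. Zhang \cite{Zh3} and Gu \cite{Gu} expressed this pairing through powers of the metrized Poincar\'e bundle. These formulas are signed sums of heights, and they do not say what the result measures. The known results on its size use the Hodge theory of a base, as in \cite{Zh4} over complex function fields and in \cite{GZ} for Gross-Schoen cycles in families. They give no exact information on a single cycle over a number field.

One is led to ask whether the height of a cycle class is the least N\'eron-Tate height needed to represent it. We answer this for codimension two classes in $h^1(A)\otimes h^1(B)\otimes h^1(B)$, where $A$ is arbitrary and $B$ has complex multiplication. These classes are Fourier transforms of one-cycles $Z$ on $A\times B\times B$. We take complex coefficients, decompose the three factors under the endomorphisms, and leave aside the summands which consist of products of divisor classes. On each remaining summand we prove (cf.\ Theorem \ref{main}) that the height of a class $\xi$ is
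\[
[\xi,\xi]=\frac1r\,\inf_Z\ d_1(Z)\,h_{23}(Z).
\]
Here $Z$ runs through the effective one-cycles of class $\xi$, in the sense of Definition \ref{system}. The number $d_1(Z)$ is the degree in the first factor, $h_{23}(Z)$ is the N\'eron-Tate height in the other two, and $r$ is the rank of the chosen summand of $h^1(A)$. The classes in question need not be algebraically trivial, as the Ceresa cycle of the Fermat quartic shows \cite{Bl2}.

The formula has the sign which the Hodge index conjecture of \cite{Bei} predicts, but our concern is the exact value. One half of it is a lower bound for the N\'eron-Tate height of every curve. The other half is an existence theorem: every class contains cycles for which this bound is as close to an equality as one likes.

For the proof we replace a curve $Z$ by the divisor of a small section on $Z\times Z$. For a suitable line bundle this does not increase the product $d_1h_{23}$. A perturbation of the bundle of size $\eta$, of either sign, changes the product by a multiple of $\eta\,(d_1h_{23}-r[\xi,\xi])$. After $n$ steps we may take $\eta$ of size $1/n$, and the divergence of the harmonic series gives both inequalities. Small sections on the square of a curve go back to Vojta \cite{Vo}, and the first order variation to Szpiro, Ullmo and Zhang \cite{SUZ}. Intersection numbers of the kind we use were computed on powers of a curve by de Jong \cite{dJ}.

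We also show (cf.\ Theorem \ref{radical}) that the vanishing of $\CH^p_{(s)}$ for $s<0$, conjectured by Beauville \cite{Bea}, holds modulo the radical of the height pairing. This needs no hypothesis on the abelian variety. On the other hand we do not obtain the formula without the two factors with complex multiplication, nor in higher codimension, and we do not prove that the pairing is non-degenerate.

The paper is arranged as follows. Section 1 collects the facts we need on canonical metrics and small sections. Section 2 reviews the height pairing and contains Theorem \ref{radical}. In Section 3 we decompose the Chow group and introduce the invariants of curves. Section 4 constructs new curves from old ones, and Section 5 proves the formula.

\section{Preliminaries on canonical metrics and small sections}

\subsection{Adelic line bundles}
All varieties are projective over $\Qb\subset\C$, and curves are smooth and connected. We use the integrable adelic line bundles of \cite{Zh2}, with complex coefficients. On a variety of dimension $n$, a product of $n+1$ of them denotes the arithmetic intersection number, divided by the degree of a field of definition. For a product of $n$ of them, $\deg$ denotes the geometric intersection number. Non-negative real combinations of nef bundles are again called nef. Both kinds of intersection numbers of nef classes are non-negative.

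On a curve, a real class $M$ of degree zero satisfies $M^2\le0$. This is the Hodge index theorem of Faltings and Hriljac; for adelic metrics see \cite{YZ1}.

If $Z$ is a curve and $\pi:W\times Z\to W$ is the projection, we write $\pi_*(MM')$ for the Deligne pairing \cite[Chapter 4]{YZ2}. It lifts the push-forward of cycle classes and satisfies the projection formula.

\subsection{The Poincar\'e bundle}
Let $G$ be an abelian variety and let $L$ be a symmetric ample rigidified line bundle with its canonical metric, which is nef. Put
\[
Q=(p_1+p_2)^*L-p_1^*L-p_2^*L
\]
on $G\times G$. We denote by:
\begin{itemize}
\item $G(W)$ the complex vector space $\Mor(W,G)\otimes\C$, with its conjugation $f\mapsto\bar f$,
\item $\E$ the algebra $\End(G)\otimes\C$, and $\Tr$ the trace on $H_1(G(\C),\C)$,
\item $a\mapsto a^\dagger$ the conjugate linear extension to $\E$ of the Rosati involution,
\item $\pr f{f'}$ the pull-back of $Q$ under $(f,f')$, extended from morphisms to $G(W)$ linearly in $f$ and conjugate linearly in $f'$.
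\end{itemize}
We have $\pr{af}{f'}=\pr f{a^\dagger f'}$ and $\pr f{f'}=\pr{\bar f'}{\bar f}$. For a morphism $f$ we have $\pr ff=2f^*L$. For any $f\in G(W)$ the class $\pr ff$ is a limit, in a finite dimensional space, of positive rational combinations of such pull-backs. We include these limits among the nef classes.

Let $Z$ be a curve. For $f\in G(Z)$ and a line bundle $M$ with divisor $\sum n_ip_i$ we put $f(M)=\sum n_if(p_i)\in G(\Qb)\otimes\C$. We use the same notation for zero-cycles on a surface.

\begin{lemma}\label{contraction}
For $f,f'\in G(Z)$ there is an element $T(f',f)\in\E$ with
\[
T(bf',af)=b\,T(f',f)\,a^\dagger,\qquad \Tr T(f',f)=\deg\pr{f'}f
\]
for $a,b\in\E$, such that for all $u,u'\in G(W)$ and all adelic line bundles $M$ on $Z$
\begin{equation}\label{eq:contr}
\pi_*\big(\pr uf\pr{f'}{u'}\big)=-\pr{T(f',f)u}{u'},\qquad
\pi_*\big(\pr fuM\big)=\pr{f(M)}u .
\end{equation}
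\end{lemma}
\begin{proof}
By linearity we may assume that all maps are morphisms. Let $T(f',f)$ be the negative of the composite
\[
G\xrightarrow{\ \varphi_L\ }\Pic^0(G)\xrightarrow{\ f^*\ }\Pic^0(Z)\xrightarrow{\ f'\ }G .
\]
The first property is clear and the trace is computed in singular cohomology. For the underlying line bundles, \eqref{eq:contr} follows from the description of the Deligne pairing as a norm and from the biadditivity of $Q$.

For the metrics it suffices to treat the universal cases $W=G^2$ and $W=G$. The difference of the two sides is then a metric on the trivial bundle, given by bounded functions $\phi_v$. Both sides are additive in $u$. So doubling $u$ transforms $\phi_v$ into $2\phi_v+\log|c|_v$, for an algebraic number $c\neq0$. Comparing suprema and infima gives $\phi_v=-\log|c|_v$, and the difference is trivial.
\end{proof}

\subsection{Colours}
A \emph{colour} is an element $e\neq0$ of $\E$ with $e=e^2=e^\dagger$ and $e\E e=\C e$. Its \emph{rank} is $\Tr e$. The Rosati involution is positive, so $1$ is a sum of mutually orthogonal colours. Two colours are \emph{equivalent} if they lie in the same simple factor of $\E$. We call $e$ and $e'$ \emph{conjugate} if $\bar e$ is equivalent to $e'$.

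An element of $eG(W)$ is said to have colour $e$. If $f,f'\in G(Z)$ have colours $e,e'$, then $T(f',f)\in e'\E e$. Hence
\begin{equation}\label{eq:schur}
T(f',f)=0\ \text{ if $e,e'$ are inequivalent},\qquad
T(f',f)=\frac{\deg\pr{f'}f}{\Tr e}\,e\ \text{ if }e=e'.
\end{equation}

Each colour belongs to a simple isogeny factor $B_0$ of $G$. If $\End(B_0)_\Q$ has index $m$ and its centre has degree $n$, the rank is $2\dim B_0/(mn)$. So the rank is one if and only if $B_0$ has complex multiplication. In this case the centre is totally imaginary, and the colour is not conjugate to itself.

The next proof uses the eigenvalue argument of \cite[Section 4]{KS}.

\begin{lemma}\label{rankone}
Let $W$ be smooth and let $f_1,\dots,f_4\in G(W)$ have the same colour $e$, of rank one. Then
\[
\pr{f_1}{f_2}\pr{f_3}{f_4}+\pr{f_1}{f_4}\pr{f_3}{f_2}=0
\]
in $\CH^2(W)_\C$ and in every arithmetic intersection number. In particular, if $f$ has colour $e$ and $u,u'\in G(W)$ are arbitrary, then $\pr fu\pr f{u'}=0$ and $\pr uf\pr{u'}f=0$.
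\end{lemma}
\begin{proof}
The last statement follows from the first, since $\pr fu=\pr f{eu}$. By polarization it suffices to show $\pr ff^2=0$ for $f$ of colour $e$.

Let $B\subset G$ be the isotypic abelian subvariety to which $e$ belongs. We can write $f=e(f'+\ii f'')$ with $f',f''\in\Mor(W,B)\otimes\R$. The claim is a polynomial identity in $f',f''$, so we may assume that these are morphisms. Then $\pr ff$ is the pull-back of
\[
\ell=\pr{e(p_1+\ii p_2)}{e(p_1+\ii p_2)}
\]
from $B^2$. This is a real combination of symmetric line bundles with canonical metrics. As an alternating form on $H_1(B^2,\R)=H_1(B,\C)$ it factors through $eH_1(B,\C)$, which has real dimension two. So $\ell^2=0$ in cohomology.

The quadratic relations between divisor classes in cohomology are spanned by rational ones. Fix such a relation. The symmetric divisor classes generate a subalgebra of $\CH^*(B^2)_\Q$ which injects into cohomology \cite{OS}. So the relation holds in $\CH^2(B^2)_\Q$.

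Since $B$ has complex multiplication, $B^2$ extends to an abelian scheme $\mathcal B$ over a ring of integers. The canonical metrics come from hermitian line bundles on $\mathcal B$. Our quadratic expression thus defines a class $x\in\widehat{\CH}{}^2(\mathcal B)_\Q$ with curvature zero and $[2]^*x=16x$. Its image in $\CH^2(\mathcal B)_\Q$ is a sum of divisors of closed fibres. These fibres are abelian varieties over finite fields, so $[2]^*$ acts on their rational divisor classes by $4$. Hence the image is zero.

By \cite[Theorem 3.3.5]{GS}, the class $x$ then comes from a $dd^c$-closed $(1,1)$-form, which we may take translation invariant. So $[2]^*x=4x$ and $x=0$. Now pull back to regular alterations of models of $W$ and pass to the limit over the models.
\end{proof}

\subsection{Small sections}
\begin{lemma}\label{cut}
Let $S$ be a smooth connected surface and let $H$ be a finite sum of classes $\pr ff$ with $f\in G(S)$. There is a sequence of adelic $\Q$-line bundles $H_n$ whose intersection numbers converge to those of $H$, and whose underlying classes converge to that of $H$ in a finite dimensional subspace of $\Pic(S)_\R$, such that the following holds.
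\begin{enumerate}
\item The class of $H_n$ contains a positive multiple $D_n$ of a smooth connected curve with
\[
(MM')|_{D_n}\le H_nMM'\qquad\text{for all nef }M,M'.
\]
\item If $\deg H^2>0$, the class of $H_n$ contains an effective $\Q$-divisor $D_n$ with
\[
\limsup_n\,(MM')|_{D_n}\le HMM'-\frac{H^3}{3\deg H^2}\deg(MM')\qquad\text{for all nef }M,M'.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Approximate $H$ by positive rational combinations of pull-backs of $L$. Approximate the canonical metric by ample hermitian models as in \cite{Zh2}, and add a small multiple of a fixed ample hermitian line bundle on a model of $S$. This gives $H_n$, which is ample on the closure of $S$ in the product of the models.

Suppose that $s\neq0$ is an integral section of $NH_n$ with supremum norm at most $e^{-Nc}$ at all archimedean places. The induction formula for intersection numbers gives, for nef $M$ and $M'$,
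\[
(MM')|_{\operatorname{div}(s)}\le N\big(H_nMM'-c\deg(MM')\big).
\]
By the arithmetic Bertini theorem \cite{Mo} there is such a section with $c=0$ whose divisor on $S$ is smooth. This divisor is ample, hence connected, which proves (1). By the arithmetic Hilbert-Samuel formula \cite[Theorem 1.4]{Zh1} and Minkowski's theorem there is such a section for every $c<H_n^3/(3\deg H_n^2)$. This proves (2).
\end{proof}

\section{Review of the height pairing and the Beauville decomposition}

\subsection{The height pairing}
By \cite{Bea} we have $\CH^p(G)_\Q=\bigoplus_s\CH^p_{(s)}(G)$, where $[n]^*$ acts on $\CH^p_{(s)}(G)$ by $n^{2p-s}$. The summands with $s\neq0$ are homologically trivial.

The Beilinson-Bloch pairing $(\ ,\ )_{\mathrm{BB}}$ is defined between homologically trivial cycles whose codimensions add up to $\dim G+1$, see \cite[Theorem 1.6]{Ku}. We divide it by the degree of the ground field. Since $[n]^*$ and $[n]_*$ are adjoint, $\CH_{(s)}$ and $\CH_{(t)}$ are orthogonal unless $s+t=2$.

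For a cycle $V$ of dimension $d$ and $s\ge1$ put
\[
\mathcal F_s(V)=\frac1{(2d+s)!}\,p_{2*}\big(Q^{2d+s}\cdot p_1^*V\big).
\]
Gu shows that the same expression, formed with the metrized bundle $Q$, is an admissible extension of this class. This gives the following statement. For a curve in its Jacobian and $s=1$ it is due to Zhang \cite[Theorems 1.5.6 and 2.3.5]{Zh3}.

\begin{theo}[\cite{Gu}, Sections 3 and 4]\label{gu}
Let $s\geq1$. The classes $\mathcal F_s(V)$ span $\CH^{d+s}_{(s)}(G)$. For every homologically trivial cycle $W$ of dimension $d+s-1$ one has
\[
(\mathcal F_s(V),W)_{\mathrm{BB}}=\frac1{(2d+s)!}\,Q^{2d+s}|_{V\times W}.
\]
\end{theo}

\subsection{The radical}
The scaling in the next proof is used in \cite[Section 3]{Gu} on special fibres. We apply it to the arithmetic intersection number itself.

\begin{theo}\label{radical}
For every abelian variety $G$ over $\Qb$, the groups $\CH^p_{(s)}(G)$ with $s<0$ or $s>2$ lie in the radical of the height pairing.
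\end{theo}
\begin{proof}
Since $\CH_{(s)}$ pairs only with $\CH_{(2-s)}$, we may assume $s\ge3$. By Fourier duality $\CH^p_{(s)}(G)=0$ for $s>p$, see \cite{Bea}. Put $d=p-s$ and $N=2d+s$. By Theorem \ref{gu} it suffices to show $Q^N|_{V\times W}=0$ for subvarieties $V,W$ of dimensions $d$ and $d+s-1$.

For a positive integer $n$ let $M=n\,p_1^*L+n^{-1}p_2^*L$. The classes $M\pm Q=n^{-1}(np_1\pm p_2)^*L$ are nef. Expanding $Q=\frac12(M+Q)-\frac12(M-Q)$ gives $|Q^N|\le M^N$ on $V\times W$. In $M^N$ only the terms with at most $d+1$ factors $p_1^*L$ are non-zero. Hence $M^N=O(n^{2d+2-N})=O(n^{2-s})$, which tends to zero.
\end{proof}

\section{A decomposition of the Chow group}

\subsection{Trilinear classes}
Let $\T\subset\CH^2(G^3)_\C$ be the subspace on which $([n_1]\times[n_2]\times[n_3])^*$ acts by $n_1n_2n_3$. This is the Chow group of $h^1(G)^{\otimes3}$ in codimension two, and it lies in $\CH^2_{(1)}(G^3)\otimes\C$. Let $u_1,u_2,u_3:G^3\to G$ be the projections. For a curve $Z$ and $z=(z_1,z_2,z_3)\in G(Z)^3$ put
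\[
\xi(Z,z)=\pi_*\big(\pr{z_1}{u_1}\pr{z_2}{u_2}\pr{z_3}{u_3}\big)\in\T .
\]

\begin{lemma}\label{form}
The classes $\xi(Z,z)$ span $\T$. There is a hermitian form on $\T$ with
\[
[\xi(Z,z),\xi(Z',z')]=-\pr{z_1}{z_1'}\pr{z_2}{z_2'}\pr{z_3}{z_3'},
\]
where the right hand side is an arithmetic intersection number on $Z\times Z'$.
\end{lemma}
\begin{proof}
Let $z$ and $z'$ be morphisms. The class $\mathcal F_1((n_1z_1,n_2z_2,n_3z_3)_*Z)$ on $G^3$ is a cubic polynomial in the $n_j$, and $\xi(Z,z)$ is its coefficient of $n_1n_2n_3$. So Theorem \ref{gu} gives the first claim. It also shows that the right hand side equals
\[
-\big(\xi(Z,z),\tfrac12(z'_*Z'-[-1]_*z'_*Z')\big)_{\mathrm{BB}} .
\]
Thus the right hand side respects all linear relations between the classes $\xi(Z,z)$. The same holds for complex $z,z'$ by trilinearity, and in the second variable by hermitian symmetry.
\end{proof}

In other words, $[\ ,\ ]$ is the height pairing between codimension two cycles and one-cycles, with the two identified by the Fourier transform. The number $[\xi,\xi]$ is the height of Fourier type of \cite{Gu} for the one-cycle which corresponds to $\xi$.

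\subsection{The summands}
For colours $e_1,e_2,e_3$, let $\T(e_1,e_2,e_3)$ be spanned by the $\xi(Z,z)$ with $z_j$ of colour $e_j$. Writing $1$ as a sum of orthogonal colours decomposes $\T$ into an orthogonal sum of such spaces. From now on we fix three colours and assume:
\begin{equation}\label{eq:hyp}
\text{$e_2$ and $e_3$ have rank one, and $e_i,e_j$ are not conjugate for $i\neq j$.}
\end{equation}
We write $r_j$ for the rank of $e_j$ and put $r=r_1$. In the situation of the introduction $G=A\times B$, the colour $e_1$ belongs to $A$, and $e_2,e_3$ belong to $B$.

If $e$ and $e'$ are equivalent, there is $w\in\E$ with $w^\dagger w=e$ and $ww^\dagger=e'$. The map $f\mapsto wf$ changes colour $e$ into colour $e'$ and preserves $\pr{\ }{\ }$. So we may and do assume that equivalent colours among the $e_j$ are equal.

\begin{rem}
The second condition in \eqref{eq:hyp} only excludes products of divisor classes. Suppose for instance that $e_3=\bar e_2$. By Lemma \ref{rankone} we have $\pr{z_2}{u_2}\pr{z_3}{u_3}=-M\pr{e_2\bar u_3}{u_2}$ with $M=\pr{z_2}{\bar z_3}$. Then \eqref{eq:contr} gives $\xi(Z,z)=-\pr{z_1(M)}{u_1}\pr{e_2\bar u_3}{u_2}$.
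\end{rem}

\begin{lemma}\label{trivial}
Let $z_j$ have colour $e_j$. Then $\xi(Z,z)=0$ if some $z_j$ is constant, or if $z_i=z_j$ for some $i\neq j$.
\end{lemma}
\begin{proof}
For $i\ne j$ we have $\pi_*(\pr{z_i}{u_i}\pr{z_j}{u_j})=0$, because $T(z_j,\bar z_i)=0$ by \eqref{eq:schur} and \eqref{eq:hyp}. This gives the first case. The second follows from Lemma \ref{rankone}, as one of $e_i,e_j$ has rank one.
\end{proof}

\subsection{Effective cycles and their invariants}
\begin{defi}\label{system}
A weighted curve consists of a curve $Z$, elements $z_j\in G(Z)$ of colour $e_j$ for $j=1,2,3$, and a real number $m>0$. With $\ell_j=\pr{z_j}{z_j}$, its class, degrees and N\'eron-Tate heights are
\[
\xi(Z)=m\,\xi(Z,z),\qquad d_j(Z)=m\deg\ell_j,\qquad h_{ij}(Z)=m\,\ell_i\ell_j .
\]
An effective cycle is a finite formal sum of weighted curves. We extend $\xi,d_j,h_{ij}$ additively and put
\[
k_1=d_1h_{23},\qquad k_2=d_2h_{13},\qquad k_3=d_3h_{12}.
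\]
\end{defi}

All these numbers are non-negative. As an example, suppose that $G$ is a polarized product with two elliptic factors $E_2,E_3$ with complex multiplication, and that $z_j=e_jf_j$ for morphisms $f_j:Z\to E_j$. Then $\ell_2\ell_3=f_2^*L\cdot f_3^*L$ is half the canonical height of the cycle $(f_2,f_3)_*Z$ on $E_2\times E_3$.

Every element of $\T(e_1,e_2,e_3)$ is the class of an effective cycle. Indeed, multiplying $z_1$ by $c\in\C$ multiplies the class by $c$. It multiplies each $k_j$ by $|c|^2$.

The substitution $z_j\mapsto s_jz_j$, $m\mapsto m/(s_1s_2s_3)$ with $s_j>0$ changes neither the class nor the $k_j$. If some $d_j$ is zero, then $z_j$ is constant on every component and the class is zero. So a cycle of non-zero class can be rescaled to have $d_1=d_2=d_3=1$. We then call it \emph{normalized}.

To keep track of errors we use the seminorm
\[
\nu(\xi)=\inf\{(d_1+d_2+d_3+h_{12}+h_{13}+h_{23})(Z)\mid\xi(Z)=\xi\}.
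\]

\subsection{Reduced curves}
A weighted curve is \emph{reduced} if $d_3>0$ and if $T(z_j,z_3)=0$ and $z_j(\ell_3)=0$ for $j=1,2$. Any weighted curve with $d_3>0$ becomes reduced when we replace $z_j$, for $j=1,2$, by
\begin{equation}\label{eq:reduce}
z_j^0=z_j-c_jz_3-p_j,\qquad c_j=\frac{\deg\pr{z_j}{z_3}}{\deg\ell_3},\qquad p_j=\frac{(z_j-c_jz_3)(\ell_3)}{\deg\ell_3}.
\end{equation}
Note that $c_j=0$ unless $e_j=e_3$.

\begin{lemma}\label{reduce}
The substitution \eqref{eq:reduce} preserves the class and does not increase $d_1,d_2,h_{13},h_{23}$.
\end{lemma}
\begin{proof}
The class is preserved by Lemma \ref{trivial}, and $\deg\ell_j$ drops by $|c_j|^2\deg\ell_3$. In $\ell_3\ell_j$ the terms which contain $c_j$ vanish by Lemma \ref{rankone}. By \eqref{eq:contr} we have $\ell_3\pr{z_j^0}{p_j}=\pr{z_j^0(\ell_3)}{p_j}=0$. Hence $\ell_3\ell_j$ drops by $\pr{p_j}{p_j}\deg\ell_3\ge0$.
\end{proof}

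\section{The construction of new curves}

\subsection{Divisors on a product of two curves}
Let $Z$ and $Z'$ be weighted curves, with weights $m,m'$ and classes $\xi,\xi'$. We mark the invariants of $Z'$ with a prime. On $S=Z\times Z'$ we multiply all intersection numbers and push-forwards by $mm'$. Let $x_j$ and $y_j$ be the pull-backs of $z_j$ and $z_j'$, and put
\[
X_j=\pr{x_j}{x_j},\quad Y_j=\pr{y_j}{y_j},\quad U_j=X_j+Y_j,\quad P_j=\pr{x_j}{y_j},\quad P_j^*=\pr{y_j}{x_j}.
\]
The classes $P_j,P_j^*$ have degree zero on the fibres of both projections. We have
\begin{equation}\label{eq:basic}
\begin{gathered}
X_iX_jY_k=h_{ij}d_k',\qquad X_iY_jY_k=d_ih'_{jk},\qquad X_iX_jX_k=Y_iY_jY_k=0,\\
P_1P_2P_3=-[\xi,\xi'].
\end{gathered}
\end{equation}

Let $\Gamma$ be the group of triples $\gamma$ of fourth roots of unity with $\gamma_1\gamma_2\gamma_3=1$. The \emph{twist} of $Z'$ by $\gamma$ is obtained by replacing $z_j'$ by $\gamma_jz_j'$. It has the same class and invariants, and it is reduced if $Z'$ is. We write $\Av$ for the average over all twists of $Z'$.

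A character $\prod\gamma_j^{n_j}$ with $\sum|n_j|\le3$ is trivial on $\Gamma$ only for $n=0$ and $n=\pm(1,1,1)$. So we have the following rule.
\begin{equation}\label{eq:av}
\parbox{0.85\textwidth}{A monomial of degree at most three in the $U_j,P_j,P_j^*$ is killed by $\Av$, unless it is $P_1P_2P_3$ or $P_1^*P_2^*P_3^*$, or contains each $P_j$ as often as $P_j^*$.}
\end{equation}

The classes $\pr{x_j-y_j}{x_j-y_j}=U_j-P_j-P_j^*$ are nef. Applying \eqref{eq:av} to their product gives $U_1U_2U_3+2\operatorname{Re}[\xi,\xi']\ge0$. As we may multiply $z_1$ by any number of modulus one, we get
\begin{equation}\label{eq:apriori}
2\,|[\xi,\xi']|\le U_1U_2U_3 .
\end{equation}
By \eqref{eq:basic} this implies $|[\xi,\xi']|\le\nu(\xi)\nu(\xi')$ for all classes. In particular the height is continuous for $\nu$.

Now let $w_j=a_jx_j+b_jy_j$ with $a_j,b_j\in\C$, and put $L_j=\pr{w_j}{w_j}$. An effective $\Q$-divisor $D$ on $S$ defines an effective cycle: we restrict the $w_j$ to the normalizations of its components, and take as weights $mm'$ times the multiplicities. This cycle has degrees $\deg(DL_j)$, heights $(L_iL_j)|_D$ and class
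\[
\xi(D)=\pi_*\big(D\pr{w_1}{u_1}\pr{w_2}{u_2}\pr{w_3}{u_3}\big),
\]
where $\pi:S\times G^3\to G^3$ is the projection. The last expression is linear in $D\in\Pic(S)_\C$.

\begin{lemma}\label{class}
Let $\{i,j,k\}=\{1,2,3\}$, let $\zeta=\pm1$ and let $D=\pr{x_i-\zeta y_i}{x_i-\zeta y_i}$. For $i=2,3$ we have
\[
\xi(D)=d_i'\Big(a_i+\frac{\zeta b_i}{r_i}\Big)a_ja_k\,\xi+d_i\Big(b_i+\frac{\zeta a_i}{r_i}\Big)b_jb_k\,\xi' .
\]
For $i=1$ the same formula holds for $\Av\xi(D)$.
\end{lemma}
\begin{proof}
We have $D=X_i+Y_i-\zeta P_i-\zeta P_i^*$. Expand $\prod\pr{w_l}{u_l}$ into eight monomials. A product has push-forward zero if no factor depends on one of the two curves, or if only one factor does and this factor has degree zero along that curve.

Consider $Y_i$. The monomials with at most one $x$ contribute nothing, by the remark just made. Those with two $x$ contribute nothing either, by the first sentence of the proof of Lemma \ref{trivial}. Hence $\xi(Y_i)=d_i'a_1a_2a_3\xi$. Symmetrically $\xi(X_i)=d_ib_1b_2b_3\xi'$.

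Consider $P_i^*=\pr{y_i}{x_i}$. The monomials with three $x$ or three $y$ contribute nothing. Suppose that $x_l$ is the only $x$ in the monomial. Integration along $Z$ replaces $\pr{y_i}{x_i}\pr{x_l}{u_l}$ by $-\pr{T(z_l,z_i)y_i}{u_l}$. For $l\neq i$ the element $T(z_l,z_i)y_i$ is a multiple of $y_i$, which is zero unless $e_l=e_i$, so the contribution vanishes by Lemma \ref{trivial}. For $l=i$ the contribution is $-(d_i/r_i)a_ib_jb_k\xi'$ by \eqref{eq:schur}.

Suppose that $y_l$ is the only $y$ in the monomial. Integration along $Z'$ gives a factor $T(z_l',\bar z_i')$. This is zero unless $l=i=1$, by \eqref{eq:hyp} and because colours of rank one are not conjugate to themselves. For $l=i=1$ a twist multiplies the contribution by $\gamma_1^2$, so its average is zero.

The class $P_i$ is treated in the same way. It contributes $-(d_i'/r_i)b_ia_ja_k\xi$, and for $i=1$ one more term, which a twist multiplies by $\bar\gamma_1\gamma_2\gamma_3=\gamma_1^{-2}$.
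\end{proof}

\subsection{Passing to a single curve}
The bound in Lemma \ref{cut}(2) is not additive over the components of a surface. For this reason we first replace an effective cycle by one curve. At the same time we bound $k_3$.

\begin{prop}\label{merge}
Let $C$ be an effective cycle of class $\xi$ with $\nu(\xi)>0$, and put $q=[\xi,\xi]$. For every $\epsilon>0$ there is a reduced normalized weighted curve $Z$ with $\nu(\xi(Z)-\xi)<\epsilon$ and
\[
k_1(Z)<k_1(C)+\epsilon,\qquad k_2(Z)<k_2(C)+\epsilon,\qquad k_3(Z)<k_1(C)+k_2(C)+|q|+\epsilon .
\]
\end{prop}
\begin{proof}
\emph{Step 1: two curves.} Let $Z$ and $Z'$ be reduced. On $Z\times Z'$ take
\[
H=\pr{x_3-y_3}{x_3-y_3},\qquad w_3=x_3,\qquad w_j=\frac{x_j}{\sqrt{d_3'}}+\frac{y_j}{\sqrt{d_3}}\quad(j=1,2).
\]
Lemma \ref{class} gives $\xi(H)=\xi(Z)+\xi(Z')$, and we have $\deg(HL_3)=d_3d_3'$. We claim that for $j=1,2$
\begin{equation}\label{eq:additive}
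\deg(HL_j)=d_j+d_j',\qquad HL_jL_3=h_{j3}+h_{j3}' .
\end{equation}
The product of $P_3$ or $P_3^*$ with $P_j$ or $P_j^*$ has degree zero. This follows from \eqref{eq:contr} and \eqref{eq:schur}, because $Z$ is reduced and $e_j,e_3$ are not conjugate. This gives the first equality. Lemma \ref{rankone} gives $HL_3=X_3Y_3$. Moreover $X_3Y_3P_j=X_3Y_3P_j^*=0$, by \eqref{eq:contr} and $z_j(\ell_3)=0$. This gives the second.

We also have, for $j=1,2$,
\begin{equation}\label{eq:stays}
\deg(H\pr{w_j}{w_3})=0,\qquad w_j(HL_3)=0 .
\end{equation}
Indeed $H\pr{y_j}{x_3}=H\pr{y_j}{y_3}$ by Lemma \ref{rankone}. The classes $\pr{x_j}{x_3}$ and $\pr{y_j}{y_3}$ are pull-backs of classes of degree zero on a curve, which gives the first equality. The point $w_j(X_3Y_3)$ is a linear combination of $z_j(\ell_3)$ and $z_j'(\ell_3')$, which gives the second.

Take the curves $D_n$ of Lemma \ref{cut}(1) and apply \eqref{eq:reduce} to each of them. By \eqref{eq:stays}, the constants $c_j,p_j$ tend to zero in a finite dimensional space. So the new maps are restrictions of elements of $G(S)$ which converge to $w_j$. Lemma \ref{cut}(1) applies to all nef classes. We therefore obtain reduced weighted curves whose classes tend to $\xi(H)$ for $\nu$, whose degrees tend to $\deg(HL_j)$, and whose heights satisfy $\limsup h_{ij}\le HL_iL_j$.

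\emph{Step 2: many curves.} Discard the components of $C$ with $d_3=0$, and reduce the others by Lemma \ref{reduce}. Then apply Step 1 repeatedly. By \eqref{eq:additive} we get one reduced curve whose class is as close to $\xi$ as we like, and whose $k_1,k_2$ exceed those of $C$ by as little as we like. Its class is non-zero, as $\nu(\xi)>0$, so we can normalize it.

\emph{Step 3: the bound for $k_3$.} Let $Z$ be reduced and normalized. Apply Step 1 with $Z'$ a twist of $Z$. By \eqref{eq:basic} and \eqref{eq:av},
\[
\Av(HL_1L_2)=2(k_1+k_2+k_3)+2[\xi(Z),\xi(Z)].
\]
Choose a twist for which $HL_1L_2$ is at most the average. We have $\xi(H)=2\xi(Z)$, and the three degrees are $2,2,1$. Divide $w_1$ by $2$ and normalize. Up to arbitrarily small errors, we obtain a reduced normalized curve with class $\xi(Z)$, whose three invariants are at most
\[
k_1,\qquad k_2,\qquad\tfrac12\big(k_1+k_2+k_3+[\xi(Z),\xi(Z)]\big).
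\]
Repeating this sufficiently often proves the proposition.
\end{proof}

\subsection{The variation}
\begin{prop}\label{vary}
There is an absolute constant $c_0$ with the following property. Let $Z$ be a reduced normalized weighted curve of class $\xi$. Put $q=[\xi,\xi]$ and $s=k_1+k_2+k_3$. Let $0<\eta\le1$ and choose a sign. Then there are effective cycles $C_n$ with $\nu(\xi(C_n)-\xi)\to0$ and
\begin{align*}
\limsup k_1(C_n)&\le k_1\mp\frac\eta{2r}(k_1-rq)+c_0\eta^2s,\\
\limsup k_2(C_n)&\le\tfrac14(k_1+3k_2+k_3+q)+c_0\eta s .
\end{align*}
\end{prop}
\begin{proof}
Let $Z'$ run through the twists of $Z$. On $Z\times Z'$ take $w_j=x_j+\ii y_j$, so that
\[
L_j=U_j-\ii P_j+\ii P_j^* .
\]
Consider the nef classes
\[
H_1=U_1\pm(P_1+P_1^*),\qquad H_j=U_j+P_j+P_j^*\quad(j=2,3),\qquad H=\eta H_1+H_2+H_3 .
\]

\emph{The class.} Lemma \ref{class} gives $\xi(H_2)=\xi(H_3)=2(1-\ii)\xi$ and $\Av\xi(H_1)=(1\pm1/r)(1-\ii)\xi$. Hence
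\[
\Av\xi(H)=\lambda\xi,\qquad\lambda=(1-\ii)\big(4+\eta(1\pm1/r)\big).
\]

\emph{The averages.} The monomial $P_jP_j^*$ has coefficient zero in $H_jL_j$. So \eqref{eq:av} gives $\Av\deg(H_iL_j)=\deg(U_iU_j)=2$ for all $i,j$, and
\[
\Av\deg(HL_j)=4+2\eta .
\]
By \eqref{eq:basic} we have $U_iU_jU_k=2(h_{ij}+h_{ik}+h_{jk})$ and $P_1P_2P_3=-q$. Here $h_{23}=k_1$, $h_{13}=k_2$ and $h_{12}=k_3$, while $h_{22}=h_{33}=0$ by Lemma \ref{rankone}. The Hodge index theorem for $\ell_1-\ell_3$ gives $h_{11}\le2k_2$, and \eqref{eq:apriori} gives $|q|\le s$. From \eqref{eq:av} we now obtain
\begin{align*}
\Av(H_2L_2L_3)&=\Av(H_3L_2L_3)=4k_1, & \Av(H_3L_1L_3)&=4k_2,\\
\Av(H_1L_2L_3)&=2s\pm2q, & \Av(H_2L_1L_3)&=2s+2q,\\
\Av(H_1H_2H_3)&=2s\mp2q, & \Av(H_1L_1L_3)&=2h_{11}+4k_2\le8k_2 .
\end{align*}
The two opposite signs in the left column come from $(-\ii)^2=-1$.

\emph{The gain from Minkowski's theorem.} For each twist we have $\deg(H_2H_3)=\deg(L_2L_3)=2$, because $Z$ is reduced. Lemma \ref{rankone} gives $\deg H_2^2=\deg H_3^2=0$. The classes $2U_j-H_j$ are nef, so $\deg(H_1H_j)\le8$ for all $j$. Therefore $4\le\deg H^2\le4+40\eta$. As the $H_j$ are nef, we also have $H^3\ge6\eta H_1H_2H_3\geq0$. It follows that
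\[
\frac{H^3}{3\deg H^2}\deg(L_2L_3)\ge\frac{\eta}{1+10\eta}H_1H_2H_3\ge\eta(1-10\eta)H_1H_2H_3 .
\]

\emph{The new cycles.} Apply Lemma \ref{cut}(2) for each twist, and add the resulting cycles with the factor $1/|\Gamma|$. We get effective cycles whose classes tend to $\lambda\xi$ and whose degrees tend to $4+2\eta$. Their heights satisfy
\begin{align*}
\limsup h_{23}&\le8k_1+\eta(2s\pm2q)-\eta(1-10\eta)(2s\mp2q)\le8k_1\pm4\eta q+40\eta^2s,\\
\limsup h_{13}&\le4k_2+2s+2q+8\eta k_2 .
\end{align*}
Let $C_n$ be obtained by dividing $w_1$ by $\lambda$. Then $\limsup k_1(C_n)$ and $\limsup k_2(C_n)$ are at most these two bounds multiplied by
\[
\frac{4+2\eta}{|\lambda|^2}=\frac18\Big(1\mp\frac\eta{2r}+O(\eta^2)\Big),
\]
where the implied constant is absolute. This gives the two inequalities.
\end{proof}

\section{A characterization of the height}
We can now identify the height with a minimal N\'eron-Tate height.

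\begin{theo}\label{main}
Let $G$ be an abelian variety over $\Qb$. Let $e_1,e_2,e_3$ be colours of ranks $r,1,1$, no two of which are conjugate. Then every $\xi\in\T(e_1,e_2,e_3)$ satisfies
\[
r\,[\xi,\xi]=\inf\{d_1(C)\,h_{23}(C)\mid C\text{ is an effective cycle of class }\xi\}.
\]
\end{theo}

\begin{rem}
\begin{enumerate}
\item The class of $C$ is prescribed modulo rational equivalence. There is no condition on the isogeny factor to which $e_1$ belongs, nor on the reduction of $G$.
\item The hypothesis on $e_2$ and $e_3$ enters through Lemma \ref{rankone} and through the factors $1/r_i$ in Lemma \ref{class}. For larger ranks, the construction of Proposition \ref{vary} loses a constant factor already at $\eta=0$, and the proof below does not apply.
\end{enumerate}
\end{rem}

\begin{proof}
Put $q=[\xi,\xi]$ and let $N$ be the infimum. If $\nu(\xi)=0$, then $q=N=0$. So we assume $\nu(\xi)>0$.

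Call a pair of real numbers $(a,b)$ \emph{attained} if there are effective cycles $C_n$ with
\[
\nu(\xi(C_n)-\xi)\to0,\qquad\limsup k_1(C_n)\le a,\qquad\limsup k_2(C_n)\le b .
\]
We may then normalize the $C_n$, so that $d_1,d_2,h_{13},h_{23}$ stay bounded. By the definition of $\nu$, we can add cycles whose degrees and heights tend to zero and reach the class $\xi$ exactly. This does not affect the two bounds. Hence $N$ is the infimum of $a$ over all attained pairs $(a,b)$. In particular $a\ge0$ for every attained pair.

Let $(a,b)$ be attained and put $\sigma=a+b+|q|$. Proposition \ref{merge} gives reduced normalized curves whose classes tend to $\xi$, and whose invariants are in the limit at most $a$, $b$ and $\sigma$. The heights of their classes tend to $q$. We apply Proposition \ref{vary} to these curves. Its bounds increase with the $k_j$. So for $c=2c_0$, for every $0<\eta\le1$ and for either sign, the pair
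\begin{equation}\label{eq:step}
\Big(a\mp\frac\eta{2r}(a-rq)+c\eta^2\sigma,\quad b+\frac{a+|q|}2+c\eta\sigma\Big)
\end{equation}
is attained as well.

Suppose that $N\neq rq$. If $N>rq$, we choose any attained pair $(a_0,b_0)$, put $\delta=N-rq$ and use the upper sign. If $N<rq$, we choose an attained pair with $a_0<rq$, put $\delta=rq-a_0$ and use the lower sign. In both cases $\delta>0$, and
\[
\pm(a-rq)\ge\delta\qquad\text{for every attained pair $(a,b)$ with }a\le a_0 .
\]
We may increase $b_0$, so we assume $b_0\ge\delta/(4rc)$.

Define $(a_{n+1},b_{n+1})$ from $(a_n,b_n)$ by \eqref{eq:step}, with
\[
\sigma_n=a_n+b_n+|q|,\qquad\eta_n=\frac\delta{4rc\,\sigma_n}.
\]
By induction, all these pairs are attained, $\eta_n\le1$, and
\[
a_{n+1}\le a_n-\frac{\delta\eta_n}{4r},\qquad b_n\le b_{n+1}\le b_n+\frac{a_0+|q|}2+\frac\delta{4r}.
\]
The second inequality gives $\sigma_n=O(n)$, so the series $\sum\eta_n$ diverges. The first inequality then gives $a_n\to-\infty$. This contradicts $a_n\ge0$.
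\end{proof}

The two halves of Theorem \ref{main} give a sharp lower bound for the heights of curves and a geometric description of the classes of height zero.

\begin{cor}
Keep the hypotheses of Theorem \ref{main}.
\begin{enumerate}
\item For every effective cycle $C$ and every $\xi\in\T(e_1,e_2,e_3)$ one has
\[
r\,|[\xi(C),\xi]|^2\le d_1(C)\,h_{23}(C)\,[\xi,\xi].
\]
If $[\xi,\xi]\neq0$, the constant $r$ cannot be increased.
\item A class $\xi\in\T(e_1,e_2,e_3)$ lies in the radical of $[\ ,\ ]$ if and only if it is the class of effective cycles $C_n$ with $d_1(C_n)\,h_{23}(C_n)\to0$.
\end{enumerate}
\end{cor}
\begin{proof}
The infimum in Theorem \ref{main} is non-negative, so the Cauchy-Schwarz inequality holds on $\T(e_1,e_2,e_3)$. Together with $r[\xi(C),\xi(C)]\le d_1(C)h_{23}(C)$, it gives the inequality in (1). Cycles of class $\xi$ which approach the infimum show that it is sharp. By the Cauchy-Schwarz inequality and the orthogonality of the summands of $\T$, a class lies in the radical if and only if its height is zero. This gives (2).
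\end{proof}

\end{document}
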